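\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title[Boundary regularity with arbitrary multiplicity]{Boundary Regularity for Varifolds with Prescribed Contact Angle and Arbitrary Multiplicity}
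\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an integral $n$-varifold in a mean convex domain of $\R^{n+1}$, stationary with a prescribed contact angle $\theta\in(0,\pi)$. We show that $V$ is classical near an open and dense subset of the set where it reaches the wall. There the contact set is a $C^{1,\alpha}$ submanifold, $V$ is a finite sum of hypersurfaces with this common boundary and with integer multiplicities, and Young's law holds. Nothing is assumed about density, tangent cones, stability, or the regularity of the wetted region. The free boundary case $\theta=\frac\pi2$ is included.
\end{abstract}
\maketitle

\section{Introduction}

A liquid at rest in a container $\Omega\subset\R^{n+1}$ occupies a region $E$ which, in the absence of bulk forces and constraints, is critical for the energy
\[
\mathcal F(E)=\mathcal H^n(\partial E\cap\operatorname{int}\Omega)-\int_{\partial E\cap\partial\Omega}\cos\theta\,d\mathcal H^n .
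\]
A smooth interface is then minimal and meets the wall at the angle $\theta$. The boundary regularity of minimizers goes back to Taylor \cite{Tay} and De Philippis--Maggi \cite{DPM}. Critical points obtained as limits or by min-max may carry multiplicity, and they are described by the following notion of Kagaya and Tonegawa \cite{KT}.

Let $\Omega$ be a closed domain with $C^2$ boundary and let $\theta\in C^1(\partial\Omega)$ take values in $(0,\pi)$. An integral $n$-varifold $V$ supported in $\Omega$ is \emph{stationary with prescribed contact angle} $\theta$ if there is a measurable set $U\subset\partial\Omega$, the wetted region, such that
\begin{equation}\label{eq:def}
\delta V(\varphi)=\delta|U|(\cos\theta\,\varphi)\qquad\text{for all }\varphi\in C^1_c\text{ tangent to }\partial\Omega .
\end{equation}
We write $V^\circ$ for the restriction of $V$ to $\operatorname{int}\Omega$, and we call $\Gamma=\partial\Omega\cap\spt\|V^\circ\|$ the \emph{contact set}.

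In the interior, Allard \cite{All72} proved that every stationary integral varifold is regular on an open and dense subset of its support. Higher multiplicity is harmless there, because one can divide by it near a point of locally least density. This reduction is not available at the wall, where sheets with different multiplicities and angles can share a boundary.

The known Allard-type boundary theorems concern a single sheet. Gr\"uter and Jost \cite{GJ} treated $\theta=\frac\pi2$ at density close to $\frac12$. G.~Wang \cite{Wang} proved regularity at points with a multiplicity-one tangent half-hyperplane, assuming bounded first variation. De Masi, Edelen, Gasparetto and Li \cite{DEGL} proved a similar theorem and deduced open and dense regularity in the part of $\Gamma$ where the density is less than one. Results with higher multiplicity, at a boundary or at an interior junction, have relied on stability or minimality; see \cite{MW,WZ,BLPS,Fle}.

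We prove the boundary counterpart of Allard's theorem, with no restriction on the density.

\begin{theorem}\label{thm:main}
Let $n\ge2$, let $\partial\Omega$ be mean convex, and let $V$ be stationary with prescribed contact angle $\theta$. Then $\Gamma$ has a relatively open and dense subset, near each point of which the following hold for some $\alpha\in(0,1)$.
\begin{enumerate}[\normalfont(a)]
\item $\Gamma$ is an $(n-1)$-dimensional $C^{1,\alpha}$ submanifold. It divides $\partial\Omega$ into two parts $\Sigma_\pm$.
\item There are integers $I\ge1$, $q_i\ge1$ and $p_\pm\ge0$ such that
\[
V=\sum_{i=1}^I q_i|\Sigma_i|+p_+|\Sigma_+|+p_-|\Sigma_-| .
\]
The $\Sigma_i$ are minimal hypersurfaces, smooth in $\operatorname{int}\Omega$ and $C^{1,\alpha}$ up to their common boundary $\Gamma$. They meet $\Sigma_+$ at angles $0<\vartheta_1<\dots<\vartheta_I<\pi$.
\item Where $\cos\theta\neq0$, the function $\chi_U$ has locally constant values $\chi_\pm$ on $\Sigma_\pm$. Young's law holds along $\Gamma$ in the form
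\[
\sum_{i=1}^I q_i\cos\vartheta_i+p_+-p_-=(\chi_+-\chi_-)\cos\theta .
\]
\end{enumerate}
\end{theorem}

Any data allowed by (b) and (c) are realized by flat sheets in a half-space, so the list of local models cannot be shortened. The case $\theta\equiv\frac\pi2$ also appears to be new.

\begin{corollary}
A stationary integral $n$-varifold with free boundary in a mean convex domain of $\R^{n+1}$ satisfies {\rm(a)} and {\rm(b)} near an open and dense subset of its contact set.
\end{corollary}

The proof has three steps. First we choose a blow-up limit $\bC_0$ that is a union of half-hyperplanes, with the least possible density and, subject to this, with the largest number of half-hyperplanes.

Next we prove excess decay near $\bC_0$. As in \cite{Wang}, the starting point is the method of Simon \cite{Sim93}. With higher multiplicity, a half-hyperplane may split in the blow-up by an arbitrarily small angle. To handle this we measure tilt with respect to the whole pencil of hyperplanes through the spine, and we show that this tilt controls the density excess. A pigeonhole argument then turns an infinitesimal splitting into a tangent cone with more half-hyperplanes, against the choice of $\bC_0$. This gives (a), and it divides $V^\circ$ into clusters of sheets that are tangent to one another along $\Gamma$.

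Finally we show that each cluster is a single hypersurface. This is a uniqueness theorem for the Cauchy problem, for a varifold that may have infinitely many necks near a rough boundary. We prove it by a Carleman estimate. This last step uses the signed excess theorem from the recent preprint \cite{OA1}, quoted as Theorem \ref{thm:OA}; the first two steps do not. We do not prove that the regular set has full $\mathcal H^{n-1}$-measure in $\Gamma$.

Section \ref{sec:main} fixes notation and states the uniqueness theorem. The model $\bC_0$ is chosen in Section \ref{sec:books}. Sections \ref{sec:tilt}--\ref{sec:decay} prove the excess decay. Section \ref{sec:UC} treats the clusters, and Section \ref{sec:proof} completes the proof.

\section{Main Theorem}\label{sec:main}

\subsection{Basic Notation}
We follow \cite{Sim83} for varifolds. All arguments are local, and constants may depend on $V$, $\Omega$ and $\theta$ near a fixed point.
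\begin{itemize}
\item $N$ is the inner normal of $\partial\Omega$ and $d$ is the distance to $\partial\Omega$. Mean convexity gives $\Delta d\le0$ near $\partial\Omega$.
\item A \emph{frame} at $z\in\partial\Omega$ is a system of orthonormal coordinates $X=(x,y)\in\R^2\times\R^{n-1}$ with origin $z$ and $e_1=N(z)$. We put $L=\{x=0\}$ and $x=r\omega$, where $\omega=(\sin\vartheta,\cos\vartheta)$. The half-hyperplane with angle $\vartheta$ and boundary $L$ is $H^\vartheta$. We put $\Pi(X)=(r,y)\in\R^n_+$.
\item $\nu$ is a unit normal to the tangent plane of the varifold in question. The \emph{tilt} $\tau$ is defined by $\tau^2=(\nu\cdot\omega)^2+|\nu_y|^2$. It vanishes exactly when the tangent plane contains $L$ and $X$.
\item A vector field $Y=(Y_0,Y')$ on $\R^n_+$ lifts to $\varphi_Y=(Y_0\omega,Y')$, which is tangent to $\{x_1=0\}$. Its divergence along the tangent plane is
\begin{equation}\label{eq:lift}
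\Div_{\nu^\perp}\varphi_Y=\Div Y+O\big((|DY|+|Y_0|/r)\,\tau^2\big).
\end{equation}
\item A \emph{book} is a varifold $\bC=\sum_{i=1}^Iq_i|H^{\vartheta_i}|+q_+|H^0|+q_-|H^\pi|$ with $0<\vartheta_1<\dots<\vartheta_I<\pi$, $q_i\in\mathbb N$, $q_\pm>0$ and $\sum q_i\cos\vartheta_i+q_+-q_-=0$. Its total multiplicity is $Q(\bC)=\sum q_i+q_++q_-$. It is \emph{flat} if $I=0$.
\end{itemize}

\subsection{Measures and Varifolds}
We work with the rectifiable varifold
\[
W=V+(1-\chi_U\cos\theta)\,|\partial\Omega| ,
\]
whose multiplicity is bounded below. By \eqref{eq:def}, $\delta W(\varphi)=\int_U\nabla\cos\theta\cdot\varphi$ for tangential $\varphi$. For normal fields, let $\lambda$ increase smoothly from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. Interior stationarity gives
\[
\delta W(\psi\nabla d)=\int_{\partial\Omega}\psi\,\Delta d\,d\|W\|-\sigma(\psi),\qquad
\sigma(\psi)=\lim_{t\to0}\frac1t\int\psi\,\lambda'(d/t)|\nabla^Wd|^2\,d\|W\| .
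\]
Thus $\sigma$ is a nonnegative measure supported in $\Gamma$, and for a bounded $\mathbf H$,
\begin{equation}\label{eq:fv}
\delta W(\varphi)=\int\mathbf H\cdot\varphi\,d\|W\|-\int N\cdot\varphi\,d\sigma,\qquad \sigma(B_\rho(z))\le C\rho^{-1}\|W\|(B_{2\rho}(z)).
\end{equation}
Since $N(X)\cdot(X-z)=O(|X-z|^2)$ on $\partial\Omega$, the usual argument \cite{GJ,KT,DeM} gives bounded mass ratios and, for $z\in\partial\Omega$ and $s<\rho$,
\begin{equation}\label{eq:mono}
\frac{\|W\|(B_s(z))}{s^n}+\int_{B_\rho(z)\setminus B_s(z)}\frac{((X-z)\cdot\nu)^2}{|X-z|^{n+2}}\,d\|W\|=\frac{\|W\|(B_\rho(z))}{\rho^n}+O(\rho).
\end{equation}
We put $Q(z)=2\Theta^n(\|W\|,z)$. Let $W_{z,\rho}$ be the rescaling of $W$ by $\rho^{-1}$, written in a frame at $z$. By \eqref{eq:fv},
\begin{equation}\label{eq:almost}
|\delta W_{z,\rho}(\varphi)|\le C\rho\|\varphi\|_{C^1}\quad\text{if }\varphi\in C^1_c(B_8)\text{ is tangent to }\{x_1=0\}.
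\end{equation}

Suppose $z_j\in\partial\Omega$, $z_j\to z$ and $\rho_j\to0$. By Allard's compactness theorem, a subsequence of $W_{z_j,\rho_j}$ converges to a rectifiable varifold $W_\infty$. It is stationary with free boundary in $\{x_1\ge0\}$ and integral in $\{x_1>0\}$. We use the following standard facts.
\begin{itemize}
\item The density is upper semicontinuous under this convergence, and the mass ratios of $W_\infty$ at wall points are at most $\frac12\omega_nQ(z)$.
\item The boundary measure $\sigma_\infty$ is the limit of the rescalings of $\sigma$. Hence each point of $\spt\sigma_\infty$ is a limit of rescaled points of $\Gamma$. Moreover $\sigma_\infty\le C\mathcal H^{n-1}$.
\item A cone with $\sigma_\infty=0$ is a flat book. A cone invariant under $n-1$ independent translations is a book. The wall points at which a cone has the density of its vertex form its spine, that is, its subspace of translation invariance.
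\end{itemize}

We use the maximum principle for stationary varifolds in two forms. If a $C^2$ function $F$ with $\nabla F\neq0$ has a local minimum on the support, then the trace of $\nabla^2F$ on $(\nabla F)^\perp$ is nonnegative there \cite{Whi}. If the support touches a connected minimal hypersurface from one side, then it contains that hypersurface \cite{SW}.

\subsection{Main Results}
Theorem \ref{thm:main} follows from Theorem \ref{thm:C1a} below and the following theorem, which does not involve the wall.

\begin{theorem}\label{thm:UC}
Given $q\in\mathbb N$ and $\alpha\in(0,1)$, there is $\eps_0=\eps_0(n,q,\alpha)>0$ with the following property. Let $\gamma:B^{n-1}_2\to\R$ satisfy $\gamma(0)=0$ and $\operatorname{Lip}\gamma\le\eps_0$. Put $D=\{(y,x_n):|y|<2,\ \gamma(y)<x_n<2\}$, and let $V$ be a stationary integral $n$-varifold in $D\times\R$. Suppose that for every $x\in D\cap B_{3/2}$ with $\varrho=\dist(x,\operatorname{graph}\gamma)\le\frac12$:
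\begin{enumerate}[\normalfont(a)]
\item over $B_{\varrho/2}(x)$, the support of $V$ lies within $\eps_0\varrho^{1+\alpha}$ of an affine graph of slope at most $\eps_0$;
\item $\|V\|(B_{\varrho/2}(x)\times\R)/|B_{\varrho/2}|$ is within $\frac18$ of $q$.
\end{enumerate}
Then, over the intersection of $D$ with a neighborhood of $0$, $V$ is $q$ times a smooth minimal graph.
\end{theorem}

\section{Limit books}\label{sec:books}

For a frame at $z$, define the tilt excess and the set of admissible multiplicities by
\[
\bT(z,\rho)^2=\int_{B_6}r^2\tau^2\,d\|W_{z,\rho}\|+\sqrt\rho,\qquad
\mathcal D_z=\{k-j\cos\theta(z):k\in\mathbb Z,\ j=0,1,2\}.
\]

\begin{lemma}\label{lem:mass}
There is $m\in\mathcal D_z$ such that, for each $\zeta=r^2\zeta_0(r,y)$ with $\zeta_0$ smooth and supported in $\overline B_3$,
\[
\int\zeta\circ\Pi\,d\|W_{z,\rho}\|=m\int_{\R^n_+}\zeta+O(\bT^2).
\]
The constant depends on $\zeta$. Only the part of $\bT$ coming from $B_4$ is used.
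\end{lemma}

\begin{proof}
If $\int\zeta=0$, then $\zeta=\Div Y$ with $Y$ supported in $B_4$ and $|DY|+|Y_0|/r\le Cr^2$. Indeed, take $(\int_0^r\zeta,0)$, cut it off at $r=1$, and add a field compactly supported in $\{r>0\}$. The claim then follows from \eqref{eq:lift} and \eqref{eq:almost}.

It remains to treat one function of integral $1$, which we take supported in $B_{1/4}((1,0))$. Let $\mathcal N(r,y)$ be the sum of the multiplicities of $W_{z,\rho}$ over the circle $\Pi^{-1}(r,y)$. The tangential Jacobian of $\Pi$ is $\sqrt{1-\tau^2}$. So on $B=B_{1/2}((1,0))$ the measures $\mathcal N\,dr\,dy$ and $\Pi_\#\|W_{z,\rho}\|$ differ in mass by $O(\bT^2)$, and $|\int\mathcal N\Div Y|\le C\bT^2\|Y\|_{C^1}$ for $Y\in C^1_c(B)$. By Lemma \ref{lem:const}, $\mathcal N$ is within $C\bT^2$ of $\int\zeta\mathcal N$ on a set of positive measure. Each circle meets the wall in two points, so $\dist(\mathcal N,\mathcal D_z)\le C\rho$ almost everywhere.
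\end{proof}

For $z\in\Gamma$, let $\mathcal L(z)$ be the set of limits of $W_{z_j,\rho_j}$ with $z_j\in\Gamma$, $z_j\to z$ and $\rho_j\to0$. If $W_\infty$ is such a limit, even with centers only in $\partial\Omega$, then its tangent cones at points of $\spt\sigma_\infty$ belong to $\mathcal L(z)$.

\begin{lemma}\label{lem:books}
For each $z\in\Gamma$, the set $\mathcal L(z)$ contains a book. Every book $\bC\in\mathcal L(z)$ satisfies $Q(\bC)\le Q(z)$ and $Q(\bC)\in\mathcal D_z$.
\end{lemma}

\begin{proof}
Start from a tangent cone at $z$. If it is not a book, then its boundary measure is nonzero and its spine has dimension at most $n-2$. So the boundary measure has a support point outside the spine, and a tangent cone at that point has a larger spine. After finitely many steps we reach a book. The last assertion follows from Lemma \ref{lem:mass}, since $\bT\to0$ along a sequence converging to a book.
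\end{proof}

The next lemma is a version of Hopf's lemma. It is the only place where mean convexity is used.

\begin{lemma}\label{lem:hopf}
There is $\eta_0>0$ with the following property. Let $V'\le V^\circ$ be integral, let $X_0\in\spt\|V'\|\setminus\Gamma$, and suppose $R=\dist(X_0,\Gamma)=|X_0-z|\le\eta_0$ with $z\in\Gamma$. Suppose that $V'$ is stationary in $B_{3R}(X_0)\cap\operatorname{int}\Omega$ and that $d\le\eta_0\dist(\cdot,\Gamma)$ on $\spt\|V'\|\cap B_{3R}(X_0)$. Put $B=B_R(X_0)$. Then:
\begin{enumerate}[\normalfont(a)]
\item for some $c>0$, we have $d(X)\ge c\dist(X,\partial B)$ for all $X\in\spt\|V'\|\cap B$ near $z$;
\item there are $X_k\in\spt\|V'\|\cap B$ with $X_k\to z$ and $\dist(X_k,\partial B)\ge\frac12|X_k-z|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $b=e^{-K|X-X_0|^2/R^2}-e^{-K}$ on the annulus $R/2\le|X-X_0|\le R$. The support of $V'$ does not meet the wall inside $B$. So for small $\eps$ we have $d-\eps b\ge0$ on the support over both boundary spheres.

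Suppose $d-\eps b$ has a negative minimum on the support. At that point $0<d<\eps b$, and the hyperplane $\nabla(d-\eps b)^\perp$ is within $C\eps$ of $(\nabla d)^\perp$. Since $\Delta d\le0$ and $\nabla^2d(\nabla d,\cdot)=0$, the trace of $\nabla^2d$ on this hyperplane is at most $C\eps^2$. The vector $X-X_0$ is almost parallel to the hyperplane, so for large $K$ the trace of $\nabla^2b$ is at least a positive constant. For small $\eps$ this contradicts the maximum principle. Hence $d\ge\eps b$.

(b) Let $X\in\spt\|V'\|\cap B$ and $t=\dist(X,\Gamma)$. In $B_t(X)$ the varifold $V'$ is stationary, has bounded mass ratio, and lies in a slab of width $C\eta_0t$. If $\eta_0$ is small, compactness and the constancy theorem show that every point of $\partial\Omega\cap B_{t/2}(X)$ is within $t/100$ of $\spt\|V'\|$.

Let $Y_k=z+(\frac34)^k(X_0-z)$. Then $\dist(Y_k,\Gamma)=|Y_k-z|$ and $\dist(Y_k,\partial\Omega)\le C\eta_0|Y_k-z|$. By induction we find $X_k\in\spt\|V'\|$ with $|X_k-Y_k|\le\frac1{10}|Y_k-z|$.
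\end{proof}

\begin{proposition}\label{prop:select}
Every open set meeting $\Gamma$ contains a smaller open set $O$ and a point $z_0\in\Gamma\cap O$ with the following property. There are a function $f=k-j\cos\theta$, a number $c_0>0$ and a book $\bC_0\in\mathcal L(z_0)$ with $I\ge1$ interior half-hyperplanes such that $Q(\bC_0)=f(z_0)$ and, for all $z\in\Gamma\cap O$:
\begin{enumerate}[\normalfont(a)]
\item $Q(z)\ge f(z)$;
\item $f(z)$ is the only element of $\mathcal D_z$ within $c_0$ of $f(z_0)$;
\item every book $\bC\in\mathcal L(z)$ with $Q(\bC)=f(z)$ has at most $I$ interior half-hyperplanes.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $Q$ is locally bounded, only finitely many functions $k-j\cos\theta$ are relevant. Choose $O$ and $c_0$ so that each of them oscillates by less than $c_0$ on $\Gamma\cap O$, and so that any two either coincide on $\Gamma\cap O$ or differ there by at least $3c_0$. Let $f$ be the lowest one whose value at some $z\in\Gamma\cap O$ equals $Q(\bC)$ for a book $\bC\in\mathcal L(z)$. Call such books \emph{minimal}. Lemma \ref{lem:books} gives (a), and (b) holds for any choice of $z_0$. It suffices to find a minimal book that is not flat; we then take $\bC_0$ to be a minimal book with the most interior half-hyperplanes.

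Suppose all minimal books are flat, and let $W_{z_j,\rho_j}$ converge to one of them, with $z_j\to\bar z$. By \eqref{eq:mono}, $Q\le f+o(1)$ on $\Gamma\cap B_{\rho_j}(z_j)$. Consider any limit of $W_{z,\rho}$ with $z\in\Gamma\cap B_{\rho_j}(z_j)$, $\rho\le\rho_j$ and $j\to\infty$. By (a) and \eqref{eq:mono}, it is a cone of density $\frac12f(\bar z)$ whose boundary measure is supported in its spine. So it is a minimal book, hence flat. By interior monotonicity, for large $j$ we get $d\le\eta_0\dist(\cdot,\Gamma)$ on $\spt\|V^\circ\|\cap B_{\rho_j/4}(z_j)$.

Fix a large $j$, and apply Lemma \ref{lem:hopf} to $V^\circ$ with $X_0$ very close to $z_j$. The number
\[
s=\liminf\big\{d(X)/\dist(X,\partial B):X\in\spt\|V^\circ\|\cap B,\ X\to z\big\}
\]
is positive and finite. Blow up along a sequence $X$ attaining it, at the scales $\dist(X,\partial B)$ and about the nearest wall points. The ball $B$ becomes a half-space $\{\ell>0\}$, with $\ell$ affine and $\nabla\ell$ almost parallel to the wall. In $\{x_1>0,\ \ell>0\}$ the support of the limit lies in $\{x_1\ge s\ell\}$, with equality at some point. By the strong maximum principle it contains the half-hyperplane $H=\{x_1=s\ell>0\}$.

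Now take tangent cones repeatedly at points of $\partial H$, each time outside the current spine. These cones contain $H$, so each base point lies in the support of the boundary measure. We end with a book $\bC\in\mathcal L(z)$ that is not flat. Since $Q(\bC)\le Q(z)\le f(z)+o(1)$, it is minimal. This is a contradiction.
\end{proof}

\section{Estimation of the tilt excess}\label{sec:tilt}

From now until the end of Section \ref{sec:decay} we fix $z_0,f,\bC_0,I$ as in Proposition \ref{prop:select}, and constants may depend on them. Put
\[
\bd(W_1,W_2)=\sup\big\{\big|\|W_1\|(g)-\|W_2\|(g)\big|:\spt g\subset\overline B_8,\ \operatorname{Lip}g\le1\big\},
\]
\[
\be(z,\rho)=\int_{B_\rho(z)}\frac{((X-z)\cdot\nu)^2}{|X-z|^{n+2}}\,d\|W\|+\sqrt\rho .
\]

\begin{definition}
A pair $(z,\rho)$, with a frame at $z$, is \emph{$\delta$-close} if $z\in\Gamma$ and each of $|z-z_0|$, $\rho$ and $\bd(W_{z,\rho},\bC_0)$ is at most $\delta$.
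\end{definition}

A rectifiable varifold is determined by its weight. So along $\delta$-close pairs with $\delta\to0$ we have $W_{z,\rho}\to\bC_0$ as varifolds in $B_8$, and $\bT\to0$.

\begin{lemma}\label{lem:drift}
Let $z\in\partial\Omega$, $s<\rho$, $\spt g\subset\overline B_8$ and $\operatorname{Lip}g\le1$. Then
\[
\bd(W_{z,\rho},W_{z,s})+\big|\|g\|_{L^2(W_{z,\rho})}-\|g\|_{L^2(W_{z,s})}\big|\le C\rho^{1/4}+C\int_s^\rho\be(z,8t)^{1/2}\,\frac{dt}t .
\]
\end{lemma}

\begin{proof}
We may assume $g$ is smooth. Testing \eqref{eq:fv} with $gX$ gives
\[
t\,\partial_t\|W_{z,t}\|(g)=-\int(\nabla g\cdot\nu)(X\cdot\nu)\,d\|W_{z,t}\|+O(t).
\]
This is $O(\be(z,8t)^{1/2})$. The same formula for $g^2$ shows that $G=\|g\|^2_{L^2(W_{z,t})}+\sqrt t$ satisfies $|tG'|\le C\,G^{1/2}\be(z,8t)^{1/2}$. Integrate both inequalities.
\end{proof}

Steps 1 and 2 of the next proof follow \cite{Sim93}. The difference is that the right-hand side is the tilt excess, so no cone has to be fitted to $W$.

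\begin{lemma}\label{lem:Loj}
There is $\delta_1>0$ such that, if $(z,\rho)$ is $\delta_1$-close and $z'=z+\rho Z\in\Gamma$ with $|Z|\le1$, then
\begin{equation}\label{eq:Loj}
|x(Z)|^2+\be(z',\rho)+\int_{B_2}|\nu_y|^2\,d\|W_{z,\rho}\|\le C\,\bT(z,\rho)^2 .
\end{equation}
Moreover, given $\gamma>0$, if $\bT(z,\rho)$ is small enough then every point of $L\cap B_1$ is within $\gamma$ of such a point $Z$.
\end{lemma}

\begin{proof}
All integrals are taken with respect to $\|W_{z,\rho}\|$ unless another domain is shown.

\emph{Step 1.} Let $\psi=\psi(|X|)$ be smooth and nonincreasing, equal to $1$ on $B_2$ and to $0$ outside $B_3$, with $\psi'^2\le C\psi$. Testing \eqref{eq:almost} with $\psi x$ gives
\[
\int\psi(1+|\nu_y|^2)=-\int\frac{\psi'r^2}{|X|}+\int\frac{\psi'}{|X|}(x\cdot\nu)(x\cdot\nu+y\cdot\nu_y)+O(\rho).
\]
In Lemma \ref{lem:mass} we have $m=f(z)$, by closeness and Proposition \ref{prop:select}(b). So the first term on the right is $f(z)\int_{\R^n_+}\psi+O(\bT^2)$. The second is at most $C\bT^2+\frac12\int\psi|\nu_y|^2$. On the other hand, \eqref{eq:mono} and $Q(z)\ge f(z)$ give
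\[
\int\psi-f(z)\int_{\R^n_+}\psi\ge\int_{B_2}\frac{(X\cdot\nu)^2}{|X|^{n+2}}-C\rho .
\]
Hence
\begin{equation}\label{eq:centered}
\be(z,2\rho)+\int_{B_2}|\nu_y|^2\le C\int_{B_4}r^2\tau^2+C\sqrt\rho .
\end{equation}

\emph{Step 2.} Wall points of $\bC_0$ outside $L$ have density $q_\pm<\frac12Q(\bC_0)$. So upper semicontinuity forces $\kappa=x(Z)$ to be small when $\delta_1$ is small. We may therefore apply \eqref{eq:centered} at $z'$, in a frame rotated by $O(\rho)$. Since $r^2\tau^2=(x\cdot\nu)^2+r^2|\nu_y|^2$, we get
\[
\be(z',\rho)\le C(\bT^2+|\kappa|^2).
\]
We have $\kappa_1=O(\rho)$ and $\kappa\cdot\nu=X\cdot\nu-(X-Z)\cdot\nu-y(Z)\cdot\nu_y$. As $\bC_0$ is not flat, $\int_{B_s(Z)}(e_2\cdot\nu)^2\ge cs^n$ once $\delta_1$ is small depending on $s$. Therefore
\[
cs^n|\kappa|^2\le C\bT^2+Cs^{n+2}(\bT^2+|\kappa|^2).
\]
Fixing $s$ small gives \eqref{eq:Loj}.

\emph{Step 3.} Consider a limit of $\delta_1$-close pairs with $\bT\to0$. It has $\tau=0$ in $B_6$. Testing with $\chi(\vartheta)\varphi_Y$ shows that it is a book there. It is not flat, being close to $\bC_0$. So its boundary measure is a positive multiple of $\mathcal H^{n-1}$ on $L$. Since $\spt\sigma\subset\Gamma$, the last assertion follows.
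\end{proof}

The following proposition produces a true tangent cone whose distance from $W$ is bounded by the tilt excess.

\begin{proposition}\label{prop:greedy}
If $(z,\rho)$ is $\delta$-close with $\delta$ small, there is $z^*=z+\rho Z^*\in\Gamma$ with $|Z^*|\le\frac12$ at which $W$ has a unique tangent cone $\bC^*$. This cone is a book, $\bd(\bC^*,\bC_0)\le C(\delta+\bT)$, and
\begin{equation}\label{eq:greedy}
\int_{B_{1/2}(Z^*)}\dist^2(X-Z^*,\spt\|\bC^*\|)\,d\|W_{z,\rho}\|\le C\,\bT(z,\rho)^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{One step.} We claim that there is $\lambda_1>0$ with the following property. If $(z,\rho)$ is $\delta_1$-close and $\bT$ is small, there are $z'\in\Gamma\cap B_{\rho/4}(z)$, a radius $\rho'\in[\lambda_1\rho,\rho/16]$, and a frame at $z'$ rotated by at most $C\bT$, such that $\bT(z',\rho')\le\frac12\bT$.

Let $J$ be large and let $s_k=2^{-k}$ for $8\le k<8+J$. For $y\in B^{n-1}_{1/4}$, Lemma \ref{lem:Loj} lets us choose measurably a rescaled point $Z(y)$ of $\Gamma$ whose distance from $(0,y)$ is much smaller than every $s_k$. Put
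\[
D_k(y)=s_k^{-n-2}\int_{B_{8s_k}(Z(y))}((X-Z(y))\cdot\nu)^2\,d\|W_{z,\rho}\| .
\]
By \eqref{eq:Loj}, $\sum_kD_k(y)\le C\bT^2$ for each $y$. Let $\xi_0=0$, and let $\xi_1,\dots,\xi_{n-1}$ be the standard basis of $\R^{n-1}$. Averaging over $k$ and over $y\in B_{1/8}$, we find $k$ and $y$ with
\[
\sum_{i=0}^{n-1}D_k(y+s_k\xi_i)\le C\bT^2/J .
\]
Write $Z_i=Z(y+s_k\xi_i)$. Take $z'=z+\rho Z_0$ and $\rho'=s_k\rho$. Take as the new $L$ the span of the projections of the vectors $Z_i-Z_0$ to $T_{z'}\partial\Omega$. By \eqref{eq:Loj} it differs from the old one by at most $C(J)\bT$. In $B_{6s_k}(Z_0)$ the new quantity $r\tau$ is bounded by $C\sum_i|(X-Z_i)\cdot\nu|+C\rho s_k^2$. Hence $\bT(z',\rho')^2\le(C/J+\sqrt{s_k}+C\rho)\bT^2$, which proves the claim.

\emph{Iteration.} Repeating the step gives pairs $(z^k,\rho_k)$ with tilt excess at most $2^{-k}\bT$, as long as they remain $\delta_1$-close. For $m\ge k$ we have $z^m\in B_{\rho_k/2}(z^k)$, so $\be(z^m,\rho_k)\le C4^{-k}\bT^2$ by \eqref{eq:Loj}. Apply Lemma \ref{lem:drift} at $z^m$, between the radii $\rho_m$ and $\rho/8$, and use \eqref{eq:Loj} to bound the distance from $z^m$ to $z+L$. This gives $\bd(W_{z^m,\rho_m},\bC_0)\le C(\delta+\bT)$. So the iteration never stops when $\delta$ is small.

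At $z^*=\lim z^k$ we have $\be(z^*,\rho_k)\le C4^{-k}\bT^2$. By Lemma \ref{lem:drift}, $W_{z^*,t}$ converges to a cone $\bC^*$ as $t\to0$. It is a book because the frames converge and the tilt excesses tend to zero. Finally, apply Lemma \ref{lem:drift} between $0$ and $\rho/8$ to $g=\min\{\dist(X,\spt\|\bC^*\|),(8-|X|)_+\}$. This gives \eqref{eq:greedy}.
\end{proof}

\section{Properties of Blow-ups}\label{sec:blow}

Let $\bS$ denote the union of $\{x_1=0\}$ and $I$ half-hyperplanes $H^{\vartheta_i}$ whose angles are close to those of $\bC_0$. Define
\[
\bE(z,\rho,\bS)^2=\int_{B_7}\dist^2(X,\bS)\,d\|W_{z,\rho}\|+\sqrt\rho .
\]
The index $i$ runs over $1,\dots,I,+,-$, where $\vartheta_+=0$ and $\vartheta_-=\pi$. Fix disjoint angular sectors around the $H^{\vartheta_i}$. In the $i$-th sector let $w$ be the signed distance to the hyperplane containing $H^{\vartheta_i}$, with $w=x_1$ for $i=\pm$. Let $p$ be the tangential gradient of $w$.

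\begin{lemma}\label{lem:cacc}
If $\psi\in C^2_c(B_7)$ and $|\psi|+r|\nabla\psi|\le K$, then
\[
\int\psi^2r^2\tau^2+\sum_i\int_{\text{sector }i}\psi^2r^2|p|^2\le CK^2\int_{\spt\psi}\dist^2(X,\bS)+C(\psi)\rho .
\]
In particular $\bT\le C\bE$.
\end{lemma}

\begin{proof}
Let $F(x)$ be homogeneous of degree $2$, smooth off $L$, and comparable to $\dist^2(X,\bS)$. Choose it equal to $w^2$ in each sector and to $x_1^2$ for $x_1\le0$. Test \eqref{eq:almost} with $\psi^2r^2\nabla F$. In the sectors, the tangential Laplacian of $F$ is $2|p|^2$ and $r^2\tau^2\le C(r^2|p|^2+w^2)$. Elsewhere on the support, $r^2\le C(F+\rho^2)$. The Cauchy--Schwarz inequality gives the result.
\end{proof}

Now let $(z_j,\rho_j)$ be $\delta_j$-close with $\delta_j\to0$, and let the angles of $\bS_j$ tend to those of $\bC_0$. Write $W_j=W_{z_j,\rho_j}$ and $E_j=\bE(z_j,\rho_j,\bS_j)$. Then $E_j\to0$ and $\rho_j=o(E_j^2)$. On compact subsets of $B_7\cap\{r>0\}$, interior monotonicity shows that $\sup|w|\to0$ and that $W_j$ splits into pieces $W_{j,i}$, one in each sector.

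We describe the blow-up by its first two moments; measure-valued blow-ups were used in a similar spirit in \cite{HS,OA2}. We have $\Pi_\#\|W_{j,i}\|\to q_i\,dr\,dy$. After passing to a subsequence, define measures $u_i$ and $h_i$ on $B_1\cap\{r>0\}$ by
\[
E_j^{-1}\Pi_\#(w\|W_{j,i}\|)\to q_iu_i\quad(1\le i\le I),\qquad u_\pm=0,\qquad E_j^{-2}\Pi_\#(w^2\|W_{j,i}\|)\to h_i .
\]
Let $\beta_i=e_2\cdot\nabla w$, computed for $\bC_0$. It is nonzero for $1\le i\le I$.

\begin{proposition}\label{prop:blow}
The following hold in $B_{1/2}\cap\{r>0\}$.
\begin{enumerate}[\normalfont(a)]
\item Each $u_i$ is harmonic. The push-forwards of $E_j^{-2}|p|^2\|W_{j,i}\|$ and $E_j^{-2}w\,p\cdot\omega\,\|W_{j,i}\|$ converge to $\frac12\Delta h_i$ and $\frac12\partial_rh_i$.
\item The variance $v_i=h_i-q_iu_i^2$ is a nonnegative function, $\sqrt{v_i}$ is subharmonic, and $v_i\to0$ uniformly as $r\to0$.
\item For small $t$, $\limsup_jE_j^{-2}\int_{\{r<t,\,|y|<1/2\}}\dist^2(X,\bS_j)\,d\|W_j\|\le Ct$.
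\item The $u_i$ are smooth up to $r=0$. There is a smooth function $\kappa$ with $\kappa(0)=0$ and $u_i(0,y)=\beta_i\kappa(y)$ for $1\le i\le I$.
\item There are $b_i\ge0$ such that $v_i\le Cr^2$ near $0$ and $\lambda^{-2}v_i(\lambda\,\cdot)\to b_i^2r^2$ in $L^1_{\rm loc}$ as $\lambda\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\zeta$ and $Y$ be compactly supported in $\{r>0\}$. Test $W_{j,i}$ with $w\varphi_Y$ and $w^2\varphi_Y$, using \eqref{eq:lift} and Lemma \ref{lem:cacc}. We find that the $(r,y)$-components of $p/E_j$ converge to $q_i\nabla u_i$ for $1\le i\le I$, and that those of $wp/E_j^2$ converge to $\frac12\nabla h_i$ for all $i$. Testing with $\zeta\nabla w$, for $1\le i\le I$, gives $\Delta u_i=0$. Testing with $\zeta w\nabla w$ shows that $|p|^2/E_j^2$ converges to $\frac12\Delta h_i$.

(b), (c) Put $\tilde w=w/E_j-u_i$ and $\tilde p=p/E_j-\varphi_{\nabla u_i}$. By (a), the quantities $\tilde w^2$, $\tilde w\tilde p$ and $|\tilde p|^2$ converge to $v_i$, $\frac12\nabla v_i$ and $\frac12\Delta v_i$. So $v_i$ is nonnegative and subharmonic. By Cauchy--Schwarz, each mollification $v$ of $v_i$ satisfies $|\nabla v|^2\le2v\Delta v$. Hence $\sqrt{v_i}$ is subharmonic.

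Fix $y$ with $|y|\le\frac12$. By Lemma \ref{lem:Loj} there are rescaled points $Z_j$ of $\Gamma$ tending to $(0,y)$. Along a subsequence, $x(Z_j)/E_j\to\kappa(y)e_2$. For $y=0$ we take $Z_j=0$. Apply Lemma \ref{lem:drift} at $Z_j$ to $g=\min\{\dist(X,\bS_j),(8-|X|)_+\}$, and use \eqref{eq:Loj}. For $s\le\frac18$ we obtain
\begin{equation}\label{eq:nonconc}
\int_{B_s(Z_j)}\dist^2(X-Z_j,\bS_j)\,d\|W_j\|\le Cs^{n+2}\log^2(1/s)\,E_j^2 .
\end{equation}
Covering $\{r<t\}$ by $Ct^{1-n}$ such balls with $s\approx t$, and using $|x(Z_j)|\le CE_j$, gives (c). Passing to the limit in \eqref{eq:nonconc} and using the mean value inequality gives
\[
v_i(r,y)+\big(u_i(r,y)-\beta_i\kappa(y)\big)^2\le Cr^2\log^2(1/r).
\]
This completes (b). It also shows that $\kappa$ is well defined and continuous, and that $u_i$ extends continuously with the boundary values in (d).

(d) Let $\zeta(r,y)$ be smooth, compactly supported in $B_{1/2}$ and independent of $r$ near $r=0$, with $\int\zeta(0,y)\,dy=0$. Test \eqref{eq:almost} with $\zeta e_2$, and split the integral at a small value $r=t$.

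In $\{r<t\}$ the integrand is $O(|\nu_y|)$, so this region contributes $O(\sqrt t\,E_j)$ by \eqref{eq:Loj}. In $\{r>t\}$ and in the $i$-th sector the integrand is
\[
\cos\vartheta_i\,\partial_r\zeta+(e_2\cdot\nabla w)\,\nabla\zeta\cdot p+O_t(w^2+|p|^2).
\]
The function $\partial_r\zeta$ has integral zero and compact support in $\{r>0\}$. It is therefore a divergence there, and its integral against $\|W_{j,i}\|$ is $O(E_j^2)$ by \eqref{eq:lift}.

Divide by $E_j$, let $j\to\infty$, integrate by parts, and let $t\to0$. We get $\int u\,\Delta\zeta=0$, where $u=\sum_{i=1}^Iq_i\beta_iu_i$. Consequently, for some constant $c$, the even extension of $u-cr$ is harmonic. Since $u(0,y)=\kappa(y)\sum q_i\beta_i^2$, the function $\kappa$ is smooth, and hence so are the $u_i$.

(e) By (b), the mean $s^{-n-1}\int_{\partial B_s\cap\R^n_+}r\sqrt{v_i}$ is nondecreasing in $s$. Define $b_i$ so that its limit as $s\to0$ equals the same mean of $b_ir$. Comparison with the harmonic majorants of $\sqrt{v_i}$ on small half-balls gives $\sqrt{v_i}\le(b_i+o(1))r$ near $0$. This upper bound and the convergence of the means imply (e).
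\end{proof}

\section{Improvement of excess}\label{sec:decay}

\begin{proposition}\label{prop:decay}
There are $\delta_2,\lambda_2,C_2>0$ with the following property. Suppose $(z,\rho)$ is $\delta_2$-close and the angles of $\bS$ are within $\delta_2$ of those of $\bC_0$. Put $E=\bE(z,\rho,\bS)$. Then there is $\lambda\in[\lambda_2,\frac1{16}]$, and there are a frame at $z$ and a set $\bS'$ differing from the old ones by at most $C_2E$, such that $\bE(z,\lambda\rho,\bS')\le\frac12E$.
\end{proposition}

\begin{proof}
Otherwise we have counterexamples with $\delta_2=\lambda_2=1/j$ and $C_2=j$. Form their blow-up. By Proposition \ref{prop:blow}(d),
\[
u_i=\beta_iD\kappa(0)\cdot y+a_ir+O(r^2+|y|^2).
\]
Rotate the frame within $\{x_1=0\}$ so that $L$ becomes $\{x_1=0,\ x_2=E_jD\kappa(0)\cdot y\}$, and turn $H^{\vartheta_i}$ by the angle $a_iE_j$. We keep the normalization $E_j$ and use the new frames and sets from now on. This subtracts the linear part of $u_i$ and leaves $v_i$ unchanged. So $u_i=O(r^2+|y|^2)$.

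If all $b_i$ vanish, then Proposition \ref{prop:blow}(c) and (e) give
\[
\limsup_jE_j^{-2}\,\bE(z_j,\lambda\rho_j,\bS_j)^2\le\lambda^{-n-2}\sum_i\int_{B_{7\lambda}\cap\R^n_+}h_i+\sqrt\lambda .
\]
The right side tends to $0$ with $\lambda$, a contradiction. It remains to rule out $b_i>0$.

We first show that, whatever the $b_i$ are,
\begin{equation}\label{eq:smalltilt}
\lim_{\lambda\to0}\ \limsup_{j\to\infty}\ \bT(z_j,\lambda\rho_j)/E_j=0 .
\end{equation}
For fixed $\lambda$, the region $\{r<t\}$ contributes $O(t)$ to $\bT^2/E_j^2$, by Lemma \ref{lem:cacc} and Proposition \ref{prop:blow}(c). In the $i$-th sector $w/r=\pm\sin(\vartheta-\vartheta_i)$, and the tangential gradient of $\vartheta$ has length $\tau/r$. Hence
\[
r^2\tau^2\cos^2(\vartheta-\vartheta_i)\le r^2|p|^2-2rw\,p\cdot\omega+w^2 .
\]
Let $\zeta\in C_c^\infty(B_7)$ be nonnegative and equal to $1$ on $B_6$. By Proposition \ref{prop:blow}(a), the square of the $\limsup$ in \eqref{eq:smalltilt} is at most
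\[
\sqrt\lambda+\lambda^{-n-2}\sum_i\int_{\R^n_+}\zeta(\cdot/\lambda)\big(\tfrac12r^2\Delta h_i-r\partial_rh_i+h_i\big).
\]
The part $q_iu_i^2$ of $h_i$ contributes $O(\lambda^2)$. For the part $v_i$, move the derivatives onto $\zeta$; there are no boundary terms since $v_i\le Cr^2$. By Proposition \ref{prop:blow}(e), its contribution tends to that of $b_i^2r^2$, which is zero. This proves \eqref{eq:smalltilt}.

Fix $\lambda$ and apply Proposition \ref{prop:greedy} to $(z_j,\lambda\rho_j)$. We obtain points $z_j^*$ and tangent books $\bC_j^*\to\bC_0$. By Lemma \ref{lem:books} and Proposition \ref{prop:select}(b), $Q(\bC_j^*)=f(z_j^*)$. So $\bC^*_j$ has at most $I$ interior half-hyperplanes. Since $\bC_j^*\to\bC_0$, it has exactly one in each of the sectors $1,\dots,I$ and none elsewhere.

Thus, in each sector, the distance in \eqref{eq:greedy} is comparable to $|w-\ell_j|$, where $\ell_j$ is an affine function on the hyperplane $\{w=0\}$. For $i=\pm$ we have $\ell_j=O(\rho_j)$. By \eqref{eq:greedy}, $\ell_j/E_j$ is bounded, so we may assume it converges to some $\ell$. Away from $r=0$, the limit of $(w-\ell_j)^2/E_j^2$ is $v_i+q_i(u_i-\ell)^2\ge v_i$. We conclude that
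\[
\int_{B_{1/16}((1/4,\,y^*))}\lambda^{-2}v_i(\lambda\,\cdot)\le C\limsup_j\bT(z_j,\lambda\rho_j)^2/E_j^2
\]
for some $y^*$ with $|y^*|\le\frac12$. Letting $\lambda\to0$ and using \eqref{eq:smalltilt}, we get $b_i=0$ for every $i$.
\end{proof}

\begin{theorem}\label{thm:C1a}
Given $\delta>0$, there are $z_1\in\Gamma\cap O$ and $\alpha\in(0,1)$ such that $\Gamma$ is a $C^{1,\alpha}$ submanifold of dimension $n-1$ near $z_1$. For $z\in\Gamma$ near $z_1$, there are a frame and a set $\bS_z$ such that $(z,t)$ is $\delta$-close for all small $t$. The set $\bS_z$ depends $C^\alpha$ on $z$, and
\begin{equation}\label{eq:cusp}
\dist(X,z+\bS_z)\le C|X-z|^{1+\alpha}\qquad\text{for }X\in\spt\|V^\circ\|\text{ near }z_1 .
\end{equation}
\end{theorem}

\begin{proof}
Since $\bC_0\in\mathcal L(z_0)$, we can choose $(z_1,8\rho)$ as close as we like. By \eqref{eq:Loj}, the pairs $(z,\rho)$ with $z\in\Gamma\cap B_{\rho}(z_1)$ are then also as close as we like, and $E=\bE(z,\rho,\spt\|\bC_0\|)$ is as small as we like.

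Iterate Proposition \ref{prop:decay} at the fixed point $z$. We get radii $\rho_k$ at which the excess is at most $2^{-k}E$. The frames and angles change by at most $C2^{-k}E$ at each step. By Lemmas \ref{lem:cacc} and \ref{lem:Loj}, $\be(z,\rho_k)\le C4^{-k}E^2$. Lemma \ref{lem:drift} then shows that the closeness is preserved, so the iteration continues indefinitely. In the limit we obtain a frame and a set $\bS_z$ with
\[
\bE(z,t,\bS_z)\le Ct^{\alpha}\qquad\text{for all }t\le\rho,
\]
for some $\alpha>0$. Comparing this estimate at $z$ and $z'$ at the scale $|z-z'|$ shows that $\bS_z$ and its spine $L_z$ are $C^\alpha$ in $z$. Interior monotonicity converts it into \eqref{eq:cusp}, with a smaller $\alpha$.

By \eqref{eq:Loj}, $\Gamma\cap B_t(z)$ lies within $Ct^{1+\alpha}$ of $z+L_z$. So near $z_1$ the set $\Gamma$ is the graph, over a closed subset of $L_{z_1}$, of a map satisfying Whitney's $C^{1,\alpha}$ condition. This subset contains a neighborhood of the origin. Otherwise an open ball in its complement would touch it, and the last assertion of Lemma \ref{lem:Loj} would fail at the touching point at small scales.
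\end{proof}

\section{Sheets of higher multiplicity}\label{sec:UC}

In this section we prove Theorem \ref{thm:UC}. The notation is independent of the preceding sections, and $\mu=\|V\|$.

\subsection{The signed excess}
Let $\Sigma$ be a smooth graph with second fundamental form $A$ and mean curvature $H$. Let $h$ be the signed distance to $\Sigma$ and $\pi$ the nearest point projection. Let $b$ be the tangential gradient of $h$ along $V$, put $e=|b|^2$, and let $\bar\nu$ be the component of $\nu$ orthogonal to $\nabla h$. Define measures on $\Sigma$ by
\[
M=\pi_\#\mu-q\,\mathrm{vol}_\Sigma,\qquad \mathsf D=\pi_\#(e\mu),\qquad \Lambda=\pi_\#\big((h^2+H^2+|\nabla H|^2)\mu\big).
\]
We quote \cite[Lemma 2.5 and Theorem 3.1]{OA1}, in the form restated in \cite[Section 3]{OA2} and specialized to codimension one.

\begin{theorem}[\cite{OA1}]\label{thm:OA}
Fix $n$, $q$, $\kappa>0$ and a bound on mass ratios. There are $J\in\mathbb N$, constants $\eps_*,C_*,T_*>0$, and a function $F$ with $F(T)/\log T\to\infty$, such that the following holds. Let $\Sigma$ have small slope and derivatives up to order $J$ bounded by $1$. Let $V$ be stationary and integral in a normal cylinder over $B_{4l}\subset\Sigma$, with support separated from the top and bottom of the cylinder.
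\begin{enumerate}[\normalfont(a)]
\item If $(\mathsf D+\Lambda)(B_{2l})\le\eps_*l^n$ and a fixed smooth average of $\pi_\#\mu$ over $B_l$ is within $\frac14$ of $q$, then $|M|(B_l)\le C_*(\mathsf D+\Lambda)(B_{2l})$.
\item If $T\ge T_*$, $(|M|+\mathsf D+\Lambda)(B_{4l})\le e^{-T}l^n$ and $l+\sup|h|\le e^{-\kappa T}$, then
\[
\int g\,d(2M-\mathsf D-C_*\Lambda)\le l^ne^{-T-F(T)}
\]
for every $g$ supported in $B_l$ with $0\le g\le1$ and $\operatorname{Lip}g\le1/l$.
\end{enumerate}
\end{theorem}

For a tangent field $Y$ on $\Sigma$, let $\tilde Y$ be the field with the same components in the coordinates $(\pi,h)$. Direct computation gives
\begin{align}
\Div_V\nabla h&=-H-|A|^2h+O(|A|^3h^2+|A|e),\label{eq:divN}\\
\Div_V\tilde Y&=\Div Y-\nabla Y(\bar\nu,\bar\nu)+O\big(|Y|(|h||\nabla H|+h^2|A||\nabla A|)\big)\notag\\
&\qquad+O\big((|A||\nabla Y|+|\nabla A||Y|)\,|h|e\big).\label{eq:divY}
\end{align}
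Testing with $\zeta^2h\nabla h$ and using \eqref{eq:divN} gives the Caccioppoli inequality
\begin{equation}\label{eq:cacc2}
\int\zeta^2e\,d\mu\le C\int\big(h^2|\nabla\zeta|^2+\zeta^2(|A|^2h^2+|h||H|)\big)\,d\mu .
\end{equation}

\subsection{The induction}
Let $r$ be a regularized distance to the graph of $\gamma$. It is comparable to the distance and satisfies $|\nabla r-e_n|\le C\eps_0$ and $|\nabla^mr|\le C_m\eps_0r^{1-m}$ for $m\ge2$. On $\{|y|<1\}$ put
\[
s=\frac r{1-|y|^2}.
\]
Let $\gap(x)$ be the diameter of the fiber of $\spt\mu$ over $x$, or $0$ if the fiber is empty. By hypothesis, $\gap\le r^{1+\alpha}$. Fix a small $s_0$ and put
\[
\delta_0=s_0^\alpha,\qquad\delta_{k+1}=\delta_k^2,\qquad P_k=\log(1/\delta_k),\qquad s_{k+1}=(1-5/P_k)s_k .
\]
Then $s_\infty=\lim s_k>0$. We shall prove by induction that
\begin{equation}\label{eq:ind}
\gap\le\delta_kr\qquad\text{on }\{s<s_k\}.
\end{equation}
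It holds for $k=0$. Assume it for all indices up to $k$, and write $\delta=\delta_k$, $P=P_k$ and $\eta=1/P$. Below, $\eps$ denotes a quantity that is small when $\eps_0$ and $s_0$ are small, uniformly in $k$.

\subsection{A center manifold}
\emph{Rough fits.} Suppose that over a closed ball $\overline B$ we have $u_-\le X_{n+1}\le u_-+a$ on $\spt\mu$, where $u_-$ solves the minimal surface equation. Put $g=\sup_{\overline B}\gap$. We claim that there is a solution $u$ on $B$ with
\begin{equation}\label{eq:rough}
u_-\le u\le u_-+a,\qquad u\le X_{n+1}\le u+g\quad\text{on }\spt\mu .
\end{equation}
Let $\mathsf t$ and $\mathsf b$ be the top and bottom of the fiber, equal to $-\infty$ and $+\infty$ on empty fibers. The upper semicontinuous function $\max(\mathsf t-g,u_-)$ lies below the lower semicontinuous function $\min(\mathsf b,u_-+a)$. Insert continuous boundary data between them and solve the Dirichlet problem. The maximum principle gives \eqref{eq:rough}.

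Cover $\{s\le(1-\eta)s_k\}$ by \emph{cells} $B_i=B_{t_i}(x_i)$ centered in this set, with $t_i=r(x_i)/P^3$, such that the balls $100B_i$ have bounded overlap. Put
\[
\omega_i=\sup_{\overline{8B_i}}\gap/r(x_i)\le C\min\{\delta,r(x_i)^\alpha\}.
\]
Start from the affine graph of hypothesis (a). Apply \eqref{eq:rough} successively on the balls $B_{cr(x_i)/P_j}(x_i)\subset\{s<s_j\}$ for $j=0,\dots,k$, and finally on $8B_i$. By \eqref{eq:ind}, consecutive fits differ by at most $C\delta_jr$, while their radii are at least $r/P_{j+1}^3$. Since $\sum_j\delta_jP_j^C$ is small, interior estimates show that the last fit $u_i^0$ satisfies
\begin{equation}\label{eq:geom}
|\nabla^mu_i^0|\le\eps r^{1-m}\quad\text{on }7B_i,\qquad 1\le m\le J+5 .
\end{equation}
Moreover $\spt\mu$ lies within $\omega_ir(x_i)$ of its graph over $8B_i$.

At every scale between $r$ and those used below, $\spt\mu$ lies in a thin slab around a plane. By compactness and the constancy theorem, the mass ratio is close to an integer at each such scale. This integer cannot jump between comparable scales, so it equals $q$. Thus Theorem \ref{thm:OA}(a) is available throughout.

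\emph{Corrected fits.} We now correct $u_i^0$ so that it fits the average of the sheets, following an idea from \cite{BDF,OA1}. Rescale so that $t_i=1$. Let $\Sigma$ be the graph of $u_i^0$ and put $\omega=P^3\omega_i$. Then $|h|\le\omega$. By \eqref{eq:cacc2} and Theorem \ref{thm:OA}(a), $\mathsf D$ and $|M|$ have mass $O(\omega^2)$ over $6B_i$.

Test with $\xi\nabla h$ and with $h\widetilde{\nabla\xi}$, and subtract. For the Jacobi operator $\mathcal J=\Delta+|A|^2$ this gives
\[
\Big|\int h\,\mathcal J\xi\,d\mu\Big|\le C\omega^2\|\xi\|_{C^2}\qquad\text{for }\xi\in C^2_c(6B_i).
\]
Let $\chi\in C_c^\infty(6B_i)$ equal $1$ on $5B_i$, and let $\mathcal G$ be the Dirichlet Green function of $\mathcal J$. Then
\[
\phi(x)=-q^{-1}\int h\,[\mathcal J,\chi]\,\mathcal G(x,\cdot)\,d\mu
\]
is a Jacobi field on $5B_i$, and its derivatives are $O(\omega)$ on compact subsets. Taking $\xi=\chi\mathcal J^{-1}\zeta$ gives $\int\zeta h\,d\mu=q\int_\Sigma\zeta\phi+O(\omega^2\|\zeta\|_{C^1})$. Write the normal graph of $\phi$ as the graph of a function $u_i$. On $4B_i$ we obtain
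\begin{equation}\label{eq:fit}
\|u_i-u_i^0\|_{C^{J+4}}\le C\omega,\qquad\|H(u_i)\|_{C^{J+2}}\le C\omega^2,\qquad\Big|\int\zeta(x)(X_{n+1}-u_i)\,d\mu\Big|\le C\omega^2\|\zeta\|_{C^1}.
\end{equation}

We claim that overlapping fits agree to second order. Let $2B_i\cap2B_j\neq\emptyset$, put $v=u_i-u_j$, and let $\omega$ be the larger of the two parameters. The function $v$ is bounded in $C^1$ and solves a linear elliptic equation with right-hand side $O(\omega^2)$. The bounds on $M$ and $h$ give
\[
\int g(x)\,d\mu=q\int g\sqrt{1+|\nabla u^0_i|^2}\,dx+O\big(\omega^2\sup|g|+\omega\operatorname{Lip}g\big).
\]
Since $|v|\le C\omega$ on $\spt\mu$, taking $g=\zeta|v|$ bounds $v$ by $C\omega$ in $L^1$, and hence in $C^1$ on a smaller set. Taking $g=\zeta v$ and using \eqref{eq:fit} then bounds $v$ by $C\omega^2$ in the dual of $C^1_c$. Interior estimates give $\|v\|_{C^{J+3}(2B_i\cap2B_j)}\le C\omega^2$.

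\emph{Gluing.} From now on $\Sigma$ is the graph obtained by gluing the $u_i$ with a partition of unity subordinate to the balls $2B_i$, and we return to the original scale. Let $\bar\omega_i$ be the maximum of $\omega_j$ over the cells with $2B_j\cap20B_i\ne\emptyset$. Then $\Sigma$ satisfies the bounds \eqref{eq:geom} up to order $J+3$. If $B_i$ meets $\{s\le(1-2\eta)s_k\}$, then over $10B_i$,
\begin{equation}\label{eq:center}
|h|\le Cr\bar\omega_i,\qquad r|H|+r^2|\nabla H|\le P^C\bar\omega_i^2,\qquad(\mathsf D+|M|)(10B_i)\le P^C\bar\omega_i^2t_i^n .
\end{equation}

\subsection{A Carleman estimate}
Regard $r$ and $s$ as functions on $\Sigma$. By \eqref{eq:geom},
\[
|\nabla s|=(1+O(\eps))\,s/r,\qquad|\nabla^2s|\le\eps s/r^2 .
\]
Define
\[
G=s^{-1-\alpha}\exp\big(-P^3\sqrt{s/s_k}\,\big),\qquad p=-\frac{sG'}G=1+\alpha+\tfrac12P^3\sqrt{s/s_k}.
\]
We have $s^2(\log G)''\ge p/2$. Since $p$ is increasing, $\int_s^\infty G\le CsG/p$. Hence, on $\Sigma$,
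\begin{equation}\label{eq:convex}
\Delta\log G\ge\frac p{4r^2}.
\end{equation}
The weight $G$ varies by a bounded factor on each $100B_i$.

Let $\chi(s)$ equal $1$ for $s\le(1-3\eta)s_k$ and $0$ for $s\ge(1-2\eta)s_k$, with derivatives of the natural size. Put
\[
\mathbf I=\int\chi\,\frac{pGh^2}{r^2}\,d\mu,\qquad\mathcal E=\sum_{B_i\cap\spt\chi\neq\emptyset}G(x_i)\,\bar\omega_i^2t_i^n,\qquad\mathcal R=P^C\delta^2\,G\big((1-4\eta)s_k\big).
\]
The first two quantities are finite, because $\bar\omega_i\le Cr^\alpha$ and $Gr^{2\alpha}$ is integrable. For the same reason, the test objects below need not vanish near $r=0$: a cut-off at $r=t$ produces errors that tend to $0$ with $t$. By \eqref{eq:center}, all terms coming from cells near $\spt\nabla\chi$ are bounded by $\mathcal R$.

By \eqref{eq:divN}, $\Delta_Vh^2\ge-Ct_i^{-2}h^2-t_i^2H^2$ over $10B_i$. The mean value inequality therefore gives
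\[
r^2\omega_i^2\le C\sup_{9B_i}h^2\le Ct_i^{-n}\int_{10B_i}h^2\,d\mu+P^Cr^2\bar\omega_i^4 .
\]
Summing over the cells and absorbing the last term, we get
\begin{equation}\label{eq:EI}
\mathcal E\le C\mathbf I+\mathcal R .
\end{equation}
We write $a\lesssim b$ to mean $a\le b+\eps\mathbf I+\mathcal R$, and $a\simeq b$ if this holds in both directions. By \eqref{eq:center} and \eqref{eq:EI}, terms of order at least three in $h$ and $b$, and terms containing $hH$ or $h\nabla H$, are bounded by $P^C\delta\,\mathcal E\lesssim0$. All integrals below carry the factor $\chi$, which we omit.

\emph{Outer variations.} Test with $h^2\widetilde{\nabla G}$ and with $Gh\nabla h$. By \eqref{eq:divN} and \eqref{eq:divY},
\begin{equation}\label{eq:outer}
\int Ge\,d\mu\simeq-\int h\,b\cdot\nabla G\,d\mu\simeq\frac12\int h^2\Delta G\,d\mu .
\end{equation}
The same computation with $G/p$ in place of $G$, together with Theorem \ref{thm:OA}(a) on each cell, gives
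\begin{equation}\label{eq:lower}
\int\frac Gp\,d(\mathsf D+|M|)\le C\mathbf I+\mathcal R .
\end{equation}

\emph{Inner variation.} Let $\xi=\nabla s/|\nabla s|$ and $Y=-\big(\int_s^\infty G\big)\nabla s/|\nabla s|^2$. Then
\[
\nabla Y=G\,\xi\otimes\xi+O(\eps G/p),\qquad|Y|\le CrG/p .
\]
Test with $\chi\tilde Y$, and use \eqref{eq:divY}, \eqref{eq:lower} and $\int_\Sigma\Div(\chi Y)=0$. This gives
\begin{equation}\label{eq:inner}
\int G(\bar\nu\cdot\xi)^2\,d\mu\simeq\int G\,dM .
\end{equation}

\emph{Signed excess.} Fix a large constant $K$. On the cell $B_i$, use $Kr(x_i)$ as the unit of length. Once $\eps$ is small in terms of $K$, the bounds \eqref{eq:geom} show that $\Sigma$ has the geometry required in Theorem \ref{thm:OA}. If $\bar\omega_i=0$, all the measures vanish on the cell. Otherwise cover the cell, with bounded overlap, by balls of radius $l=\bar\omega_i^{1/4}$ in these units. They are much smaller than the cell.

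On each such ball, \eqref{eq:cacc2} and Theorem \ref{thm:OA}(a) show that $l^{-n}(|M|+\mathsf D+\Lambda)(B_{4l})\le C\bar\omega_i^{3/2}$. Let $e^{-T}$ be the larger of this normalized quantity and $\bar\omega_i^3$. Then $T\ge P$, and Theorem \ref{thm:OA}(b) applies with $\kappa=\frac1{15}$. Apply it to the product of $\chi G$ with a partition of unity, and sum over all balls and cells. Using \eqref{eq:center}, for any fixed $m$ and large $P$ we obtain
\[
\int G\,d(2M-\mathsf D)\le CK^{-2}\,\mathbf I+P^{C-m}\mathcal E+\mathcal R .
\]
Here the first term comes from the part $h^2$ of $\Lambda$. Combining this with \eqref{eq:EI}, \eqref{eq:outer} and \eqref{eq:inner} gives
\begin{equation}\label{eq:upper}
\int G(\bar\nu\cdot\xi)^2\,d\mu\lesssim\frac14\int h^2\Delta G\,d\mu+CK^{-2}\,\mathbf I .
\end{equation}

\emph{Conclusion.} The vector $\nabla G$ is parallel to $\xi$, and $|b\cdot\xi|\le|\bar\nu\cdot\xi|$. So, pointwise,
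\[
G(\bar\nu\cdot\xi)^2\ge-h\,b\cdot\nabla G-\frac{h^2|\nabla G|^2}{4G}.
\]
Integrate, and use \eqref{eq:outer}, \eqref{eq:upper} and \eqref{eq:convex}:
\[
\frac1{16}\mathbf I\le\frac14\int h^2G\,\Delta\log G\,d\mu\lesssim CK^{-2}\,\mathbf I .
\]
Choose first $K$ large and then $\eps_0$ and $s_0$ small. We obtain $\mathbf I\le\mathcal R$ and $\mathcal E\le\mathcal R$, after increasing the constant in $\mathcal R$.

\begin{proof}[Proof of Theorem \ref{thm:UC}]
Let $s(x)<s_{k+1}$. If $r(x)^\alpha\le\delta^2$, then $\gap(x)\le\delta^2r(x)$ by hypothesis. Otherwise, let $B_i$ be a cell containing $x$. Then $t_i^{-n}\le e^{CP}$, and the bound $\mathcal E\le\mathcal R$ gives
\[
\omega_i^2\le e^{CP}\,\frac{G((1-4\eta)s_k)}{G((1-5\eta)s_k)}\le e^{CP-cP^2}\le\tfrac14\delta^4 .
\]
This proves \eqref{eq:ind} for $k+1$. Hence $\gap=0$ on $\{s<s_\infty\}$, which contains the intersection of $D$ with a neighborhood of $0$. By \eqref{eq:rough}, $\spt\mu$ is locally contained in a minimal graph there. The constancy theorem and hypothesis (b) finish the proof.
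\end{proof}

\section{Proof of Main Results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set of points near which (a)--(c) hold is relatively open in $\Gamma$. So it suffices to find one such point in any open set meeting $\Gamma$. Apply Proposition \ref{prop:select}, and then Theorem \ref{thm:C1a} with a small $\delta$. This gives a point $z_1$ near which (a) holds.

Apply \eqref{eq:cusp} with $z$ a point of $\Gamma$ nearest to $X$. It shows that near $z_1$ we have
\[
V^\circ=V_1+\dots+V_I+V_++V_- ,
\]
where the supports are disjoint in $\operatorname{int}\Omega$. Each part is therefore stationary there. The part $V_i$ is tangent to the $i$-th half-hyperplane of $\bS_z$ at each $z\in\Gamma$, and $d\le C\dist(\cdot,\Gamma)^{1+\alpha}$ on the supports of $V_\pm$.

The parts $V_\pm$ vanish near $z_1$. Otherwise Lemma \ref{lem:hopf} would give $z\in\Gamma$ and points $X_k\to z$ in one of their supports with $d(X_k)\ge c|X_k-z|$. This contradicts the last bound.

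For $1\le i\le I$, take the hyperplane containing the $i$-th half-hyperplane of $\bS_{z_1}$ as the base $\R^n$, and dilate by a large factor. Then $V_i$ satisfies the hypotheses of Theorem \ref{thm:UC} with $q=q_i$, where the graph of $\gamma$ is the projection of $\Gamma$. Indeed, hypothesis (a) follows from \eqref{eq:cusp} and the continuity of $\bS_z$, and hypothesis (b) follows from $\delta$-closeness. Hence $V_i=q_i|\Sigma_i|$ near $z_1$ for a minimal graph $\Sigma_i$. Interior estimates, \eqref{eq:cusp} and the H\"older continuity of $\bS_z$ show that $\Sigma_i$ is $C^{1,\alpha}$ up to $\Gamma$.

It remains to examine the wall. Let $m_V$ be the multiplicity of $V$ on $\partial\Omega$. Near points of $\Sigma_\pm\setminus\Gamma$ the varifold $V^\circ$ vanishes. So \eqref{eq:def} shows that $m_V-\chi_U\cos\theta$ has bounded distributional gradient on each side of $\Gamma$, and is therefore Lipschitz there. Since $m_V$ is an integer and $|\cos\theta|<1$, it follows that $m_V$ equals a constant $p_\pm$ on $\Sigma_\pm$ near $z_1$. It also follows that $\chi_U$ is locally constant on each side where $\cos\theta\ne0$. This proves (b).

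At $z\in\Gamma$ near $z_1$, the tangent cone of $W$ is the book with half-hyperplanes $q_i|H^{\vartheta_i(z)}|$ and wall multiplicities $q_\pm=p_\pm+1-\chi_\pm\cos\theta(z)$. Its balance condition $\sum q_i\cos\vartheta_i+q_+-q_-=0$ is the identity in (c).
\end{proof}

\appendix
\section{A constancy lemma}

The following is a quantitative form of Allard's strong constancy lemma \cite{All86}.

\begin{lemma}\label{lem:const}
Let $\mathcal N\in L^1(B_2)$ satisfy $|\int\mathcal N\Div Y|\le\eps\|Y\|_{C^1}$ for all $Y\in C^1_c(B_2)$. Fix $\zeta\in C^\infty_c(B_1)$ with $\int\zeta=1$, and put $m=\int\zeta\mathcal N$. Then for all $t>0$,
\[
\big|\{x\in B_1:|\mathcal N(x)-m|>t\}\big|\le C\eps/t .
\]
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, $D\mathcal N=\Div\mathsf F+\mathsf g$ for measures $\mathsf F$ and $\mathsf g$ of mass at most $C\eps$. After mollifying, we may assume all three are smooth. Let $\Phi_x$ be the fundamental solution of the Laplacian with pole $x\in B_1$, and let $\chi\in C^\infty_c(B_2)$ equal $1$ on $B_{3/2}$. Then $\Delta(\chi\Phi_x)=\delta_x-k_x$, where $k_x$ is smooth, uniformly in $x$, and has integral $1$. Therefore
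\[
\mathcal N(x)-m=\int\mathcal N\,\Delta(\chi\Phi_x)+\int\mathcal N\,(k_x-\zeta).
\]
The last term is $O(\eps)$, since $k_x-\zeta$ is the divergence of a compactly supported field that is bounded in $C^1$. The first term is a Calder\'on--Zygmund operator applied to $\chi\mathsf F$, plus integrals of $\mathsf F$ and $\mathsf g$ against kernels bounded by $C|x-\cdot|^{1-n}$. The weak type $(1,1)$ estimate gives the result.
\end{proof}

\end{document}
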